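\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[An extension theorem and non-proper Busemann functions]{An extension theorem and its applications to open three-manifolds with non-proper Busemann functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\smax}{\operatorname{smax}}

\begin{document}

\begin{abstract}
This paper has two parts. In the first we prove an extension theorem for metrics with nonnegative Ricci curvature and a round conical end on $\R^n$, $n\geq3$: any compact piece can be placed far inside a long, almost cylindrical region, closed at one side, of another such metric. In the second we iterate this theorem and obtain a complete metric with positive Ricci curvature on $\R^3$ whose Busemann functions are unbounded from below. This settles the properness problem for Busemann functions in the one dimension not covered by the examples of Pan and Wei. The same construction shows that a noncollapsed manifold with positive Ricci curvature can have a bounded isoperimetric profile and almost Euclidean volume growth.
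\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about open manifolds with nonnegative curvature has been obtained through Busemann functions. Recall that the Busemann function of a ray $\gamma$ and the Busemann function at a point $p$ are
$$b_\gamma(x)=\lim_{t\to\infty}\bigl(t-d(x,\gamma(t))\bigr),\qquad b_p(x)=\lim_{t\to\infty}\bigl(t-d(x,\partial B_t(p))\bigr).$$
When the sectional curvature is nonnegative, $b_p$ is convex and proper. An exhaustion of this kind is the starting point of the soul theorem of Cheeger and Gromoll (\cite{CG72}). When only the Ricci curvature is nonnegative, convexity is lost, and the following problem has been studied for a long time.

\medskip
\noindent\textbf{Problem A.} \emph{Is $b_p$ proper on every open $n$-manifold with $\Ric\geq0$?}
\medskip

Shen (\cite{Sh93}) showed that properness restricts the topology when $\Ric>0$. The answer is known to be affirmative under several additional hypotheses. Kasue (\cite{Ka88}) treated the case $\sec\geq-\kappa(d(p,\cdot))$, where $\kappa$ is nonincreasing and $\int^\infty r\kappa(r)\,dr<\infty$. Shen (\cite{Sh96}) treated Euclidean volume growth. Sormani (\cite{So98}, \cite{So00}) treated linear volume growth, and Huang (\cite{H17}) extended her diameter estimates to $\mathrm{RCD}(0,N)$ spaces.

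Pan and Wei (\cite{PW22}) gave a negative answer for every $n\geq4$. Their examples are universal covers of manifolds with $\Ric>0$ and fundamental group $\mathbb{Z}$. By a theorem of Schoen and Yau (\cite{SY82}) there are no such manifolds in dimension three, and to our knowledge Problem A has remained open for $n=3$.

A second problem concerns volume. Write $V(x,r)=\vol(B_r(x))$, and call a manifold noncollapsed if $\inf_xV(x,1)>0$.

\medskip
\noindent\textbf{Problem B.} \emph{On a noncollapsed open manifold with $\Ric\geq0$, is $\inf_xV(x,r)$ comparable to $V(p,r)$? In particular, does a bounded isoperimetric profile force linear volume growth?}
\medskip

As far as we know, the first question goes back to the work of Coulhon and Saloff-Coste (\cite{CS93}), who bounded the profile from below in terms of $\inf_xV(x,r)$. Antonelli and Pozzetta (\cite{AP23}) answered the second question affirmatively for nonnegative sectional curvature. Zhu (\cite{Z25}) obtained related characterizations of linear volume growth for $\Ric\geq0$.

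Our examples for both problems have thin cross sections, as do the spaces in \cite{H17}. There, a Busemann function is viewed as a distance function, and the measure is shown to be monotone along its gradient flow. Where the measure is almost constant, the region between two level sets is almost a cylinder, and thin cross sections then control the Busemann function. Linear volume growth makes this happen at all large scales.

A similar control holds one scale at a time. A thin cross section determines $b_p$ on the whole bounded region which it cuts off, whatever the manifold does further out. If that region is long and $p$ lies far from its closed side, then $b_p$ is very negative on the closed side. The difficulty is to repeat this infinitely often. An exact cylinder cannot be reopened, because a measure which has stopped increasing along the flow of a distance function never increases again (see Section 4.4 of \cite{H17}). Our first result shows that almost cylinders do not have this defect.

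\begin{thm}\label{main-1}
Suppose $n\geq3$, $g$ is an admissible metric on $\R^n$, $p$ is the origin, and $L\geq100$. Then there is $\sigma_0>0$ with the following property. For every compact set $E$ there are $\lambda\geq1$ and $\Gamma>0$ such that, for every $\sigma\in(0,\sigma_0]$, there is an admissible metric $g'$ on $\R^n$ with slope $\sigma$ which equals $g$ on $E$ and satisfies the following.
\begin{enumerate}
\item There are a bounded open set $U\ni p$ and a function $Z:\overline U\to[-\lambda L,\lambda L^2]$ with $\lambda$-dense image, such that $Z(p)=0$, $Z=\lambda L^2$ on $\partial U$, and
\begin{align}\label{1.1}
\bigl|d_{g'}(x,x')-|Z(x)-Z(x')|\bigr|\leq22\lambda\qquad\text{for all }x,x'\in\overline U.
\end{align}
\item $U$ contains an isometric copy of the cap $T_{3/L}$, on which $Z=-\lambda L$.
\item $V_{g'}(p,r)\leq\Gamma r$ for $1\leq r\leq1/\sigma$.
\item $\Ric_{g'}>0$ along the boundary of a bounded open set $\Omega\supset E$.
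\end{enumerate}
\end{thm}

Admissible metrics are defined in Section \ref{sec2}. Roughly speaking, they have $\Ric\geq0$ and bounded geometry, and their end is that of a round cone $\{|y|=\sigma z\}\subset\R\times\R^n$. The number $\sigma$ is the slope. The cap $T_\beta$, defined in Section \ref{sec4.3}, is a rotationally symmetric disc of bounded width and of length at least $1/\beta$. The function $Z$ need not be continuous.

The proof has two steps. We first change the link of the conical end from a small round sphere to a very thin sphere of diameter close to $\pi$. This is possible because, up to a quadratic term, the radial Ricci curvature depends only on the measure along the radial flow. The method of slowly varying links is due to Perelman (\cite{Pe97}) and to Colding and Naber (\cite{CN13}); we prove the version we need. We then observe that the new cone is the tangent cone at a vertex on the \emph{side} of a long convex hypersurface, and we insert the whole previous manifold at this vertex. The scheme of inserting each stage at a cone point of the next one was used by Bru\`e, Naber and Semola (\cite{BNS25}).

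In the second part of the paper we iterate Theorem \ref{main-1} and answer Problem A.

\begin{thm}\label{main-2}
For every $n\geq3$, there is a complete metric on $\R^n$ with $\Ric>0$ such that
\begin{align}\label{1.2}
\liminf_{x\to\infty}\frac{b_p(x)}{d(p,x)}=-1.
\end{align}
The Busemann functions of all points and of all rays are unbounded from below, and all of their level sets are noncompact.
\end{thm}

Thus Problem A has an affirmative answer only for $n\leq2$. The metric in Theorem \ref{main-2} can be chosen with further properties.

\begin{thm}\label{main-3}
Suppose $n\geq3$, $\kappa:[0,\infty)\to(0,\infty)$ is nonincreasing with $\int_0^\infty r\kappa(r)\,dr=\infty$, and $\omega:[0,\infty)\to(0,\infty)$ tends to infinity. Then the metric in Theorem \ref{main-2} can be chosen so that
\begin{enumerate}
\item it is noncollapsed, $|\sec|\leq2$, and $\sec\geq-\kappa(d(p,\cdot))$;
\item its isoperimetric profile is bounded, and $\inf_xV(x,r)\leq C(n)r$ for all $r\geq1$;
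\item a prescribed one of the following two conditions holds:
$$\text{\rm(a)}\quad V(p,r)\geq\frac{r^n}{\omega(r)}\ \text{ for all large }r;\qquad\text{\rm(b)}\quad\liminf_{r\to\infty}\frac{V(p,r)}{r\,\omega(r)}=0.$$
\end{enumerate}
\end{thm}

Properties (1), (2) and (a) answer both questions of Problem B in the negative. Theorem \ref{main-3} also shows that the three sufficient conditions above are sharp. By (1), Kasue's integral condition cannot be weakened. By (a), Shen's hypothesis cannot be relaxed by any unbounded factor. By (b), the same is true of Sormani's hypothesis in its equivalent form $\liminf_{r\to\infty}V(p,r)/r<\infty$ (see (\ref{CY})).

Under linear volume growth, a space which does not split has the half-line, based at its endpoint, as its only tangent cone at infinity (see \cite{So00}, \cite{H17}). Our examples behave differently.

\begin{prop}\label{main-4}
The tangent cones at infinity of the metrics constructed for Theorem \ref{main-3} include $(\R,0)$ and $([0,\infty),a)$ for every $a\geq0$.
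\end{prop}

In particular, non-polar tangent cones, first found by Menguy (\cite{Me00}) in higher dimensions, already occur at infinity in dimension three.

Finally, the monotonicity of the measure shows why the two problems are solved together. In every noncollapsed manifold which has large balls of linear volume but superlinear volume growth, the Busemann function has arbitrarily deep wells.

\begin{thm}\label{main-5}
Suppose $M$ is a noncollapsed open manifold with $\Ric\geq0$ and
$$\liminf_{r\to\infty}\frac{\inf_xV(x,r)}{r}<\infty.$$
Then either $M$ has linear volume growth, or for every $H>0$ and every compact set $E$ there is a nonempty bounded open set $U\subset M\setminus E$ with $\inf_Ub_p\leq\min_{\partial U}b_p-H$.
\end{thm}

The cylinders in this paper are either explicit or given by the splitting theorem, so we do not need to quote the almost rigidity theorem of \cite{H17}. Two properties of Busemann functions are proved in Section \ref{sec3}: the first resembles a step in its argument, and the second, which we take from it, is used for Theorem \ref{main-5}.

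\section{Preliminaries}\label{sec2}

An open manifold is a complete, connected, noncompact Riemannian manifold without boundary. Its isoperimetric profile at $s>0$ is the infimum of the boundary areas of bounded smooth domains of volume $s$.

Suppose $M^n$ is open and $\Ric\geq0$. By the Bishop--Gromov inequality, $V(x,r)/r^n$ is nonincreasing in $r$. The scale invariant form of the Calabi--Yau estimate (\cite{Y76}) is
\begin{align}\label{CY}
\frac{V(x,r)}{r}\leq C(n)\frac{V(x,R)}{R}\qquad\text{for }0<r\leq R.
\end{align}
By \cite{CG71}, $|\nabla b_\gamma|=1$ almost everywhere and $\Delta b_\gamma\geq0$ in the sense of distributions. If $M$ has two ends, it is the product of $\R$ and a compact manifold. By \cite{CC96}, a pointed Gromov--Hausdorff limit of $n$-manifolds with $\Ric\geq0$ splits along every line which it contains. By \cite{Mi68}, finitely generated subgroups of $\pi_1(M)$ have polynomial growth.

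We write points of $\R^{n+1}$ as $(z,y)$, with $z\in\R$ and $y=(y_1,y')\in\R\times\R^{n-1}$. Let $K\subset\R^{n+1}$ be a closed convex set with nonempty interior. The smooth part of $\partial K$ has $\sec\geq0$. The nearest point projection onto $K$ is $1$-Lipschitz and maps $\R^{n+1}\setminus\mathrm{int}K$ to $\partial K$. Hence boundary area is monotone under inclusion of compact convex bodies. If $K$ is unbounded, contains no line and has smooth boundary, then $\partial K$ is diffeomorphic to $\R^n$.

Fix a smooth, even, convex function $\chi$ with $\chi(u)=|u|$ for $|u|\geq\frac1{10}$, and put $\smax(a,b)=\frac12(a+b+\chi(a-b))$. This function is smooth, convex and nondecreasing in each variable. Moreover,
\begin{align}\label{smax}
\max(a,b)\leq\smax(a,b)\leq\max(a,b)+\tfrac1{20},
\end{align}
and the first inequality is an equality when $|a-b|\geq\frac1{10}$.

We call a point $x$ of a Riemannian manifold $(M^n,g)$ \emph{tame} if $|\sec|\leq1$ at $x$ and there is an embedding $\Psi$ of the Euclidean unit ball $\mathbb{B}^n$ with $\Psi(0)=x$ and $\frac14g_{\mathrm{Eucl}}\leq\Psi^*g\leq4g_{\mathrm{Eucl}}$. This condition depends only on $B_2(x)$, and it implies $V(x,1)\geq4^{-n}\vol(\mathbb{B}^n)$. A point $x$ of a hypersurface is tame if $B_2(x)$ is relatively compact and has principal curvatures at most $\frac1{10}$ in absolute value. Indeed, the hypersurface is then a graph, with gradient at most $1$, over the unit ball of its tangent plane at $x$.

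From now on $\kappa$ is a fixed function as in Theorem \ref{main-3}. For Theorem \ref{main-2} one may take $\kappa\equiv1$.

\begin{defn}
A complete metric on $\R^n$ is \emph{admissible} with slope $\sigma>0$ if
\begin{description}
\item[(A)] $\Ric\geq0$ and $\sec\geq-\frac12\kappa(d(p,\cdot))$;
\item[(B)] every point is tame;
\item[(C)] the complement of a compact set is isometric to $\{|y|=\sigma z,\ z>z_0\}$ for some $z_0>0$.
\end{description}
\end{defn}

\section{Properties of Busemann functions}\label{sec3}

In this section $M$ is an open manifold. The functions $t-d(\cdot,\partial B_t(p))$ are $1$-Lipschitz, and at each point they are bounded and eventually monotone in $t$. So they converge to $b_p$ uniformly on compact sets. It follows from the definitions that
\begin{align}\label{3.1}
b_p(p)=0,\qquad|b_p-b_q|\leq d(p,q),\qquad b_\gamma\leq b_{\gamma(0)}.
\end{align}

The first lemma says that, on the bounded side of a thin cross section, $b_p$ is almost a distance function.

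\begin{lem}\label{lem3.1}
Suppose $U\subset M$ is a bounded open set. Then for every $x\in U$,
$$0\leq b_p(x)+d(x,\partial U)-\min_{\partial U}b_p\leq\diam(\partial U).$$
\end{lem}

\begin{proof}
If $\overline U\subset B_t(p)$, every curve from $x$ to $\partial B_t(p)$ meets $\partial U$. Hence
$$d(x,\partial B_t(p))=\min_{x'\in\partial U}\bigl(d(x,x')+d(x',\partial B_t(p))\bigr).$$
Letting $t\to\infty$, we get $b_p(x)=\max_{x'\in\partial U}(b_p(x')-d(x,x'))$. The lemma follows, because the oscillation of $b_p$ on $\partial U$ is at most $\diam(\partial U)$.
\end{proof}

The second lemma is an integrated form of the monotonicity of the measure along the gradient flow of a Busemann function (compare Section 6.1 of \cite{H17}).

\begin{lem}\label{lem3.2}
Suppose $\Ric\geq0$ and $U$ is a bounded open set containing $B_R(p)$. Then
$$V(p,R)\leq2R\,\vol\{x\mid d(x,\partial U)\leq1\}.$$
\end{lem}

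\begin{proof}
Let $b=b_\gamma$ for a ray $\gamma$ from $p$. Put $\psi=\max\{0,1-d(\cdot,U)\}$ and $F(s)=\min\{2R,\max\{s+R,0\}\}$. Testing $\Delta b\geq0$ against the nonnegative, compactly supported Lipschitz function $\psi F(b)$ gives
$$\int_{\{|b|<R\}}\psi\leq-\int F(b)\langle\nabla b,\nabla\psi\rangle\leq2R\int|\nabla\psi|.$$
Since $\psi=1$ and $|b|<R$ on $B_R(p)$, this proves the lemma.
\end{proof}

\section{Properties of cones and convex hypersurfaces}\label{sec4}

Throughout this section $n\geq3$.

\subsection{Changing the link of a cone}

The following is a variant of Lemma 2.1 of \cite{CN13}. We need exact cones at both ends and a lower bound for the sectional curvature.

\begin{prop}\label{prop4.1}
Suppose $\bar h_s$, $s\in[0,1]$, is a smooth path of metrics on $\Sp^{n-1}$ with $\sec>1$, whose volumes satisfy $V_1<V_0$ and $V_1\leq V_s$ for all $s$. Then for every sufficiently large $r_0$, there is a metric $\hat g=dr^2+g_r$ on $(0,\infty)\times\Sp^{n-1}$ such that
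\begin{enumerate}
\item $\hat g=dr^2+r^2\bar h_0$ for $r\leq r_0$, and for some $r_1>r_0$ the region $\{r\geq r_1\}$ is isometric to the complement of a ball about the vertex in the cone over $\bar h_1$;
\item $\Ric\geq0$, and $\Ric>0$ along some level set of $r$ in $\{r_0<r<r_1\}$;
\item $\sec\geq-\frac12\kappa(2r)$;
\item every point with $r\geq r_0/2$ is tame.
\end{enumerate}
\end{prop}

\begin{proof}
Put $h_s=(V_1/V_s)^{2/(n-1)}\bar h_s$ and $A=(V_0/V_1)^{1/(n-1)}>1$. Then $A^2h_0=\bar h_0$ and $h_1=\bar h_1$. All $h_s$ have the same volume and satisfy $\sec\geq k_0$ for some $k_0>1$. By Moser's theorem (\cite{Mo65}), after pulling back by an isotopy starting at the identity, we may assume that their volume forms agree. Then $\Theta_s=\frac12h_s^{-1}\partial_sh_s$ is traceless.

Let $t=\log r$, and let a dot denote $d/dt$. Consider
$$\hat g=dr^2+f(r)^2h_{\tau(t)},$$
where $f$ is concave, $f(0)=0$, $1\leq f'\leq A$, and $\tau:\R\to[0,1]$ satisfies $0\leq\dot\tau\leq1$. Note that $r\leq f\leq Ar$. The shape operator of the level sets of $r$ is
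$$W=\frac{f'}{f}\,\mathrm{Id}+\frac{\dot\tau}{r}\,\Theta_\tau.$$
The Gauss, Codazzi and Riccati equations express the curvature of $\hat g$ through the intrinsic curvature of the level sets, $W$, and the first derivatives of $W$. At a given point, compare $\hat g$ with the warped product $g^s=dr^2+f^2h_s$, where $s$ is frozen at the value of $\tau$ at this point. These equations give
\begin{align}\label{4.1}
|\sec_{\hat g}-\sec_{g^s}|+|\Ric_{\hat g}-\Ric_{g^s}|\leq C\,\frac{\dot\tau+|\ddot\tau|}{r^2}.
\end{align}
Since $\Theta$ is traceless, they also give, for unit vectors $X\perp\partial_r$,
\begin{align}\label{4.2}
\Ric_{\hat g}(\partial_r,\partial_r)=-(n-1)\frac{f''}{f}-\frac{\dot\tau^2}{r^2}\mathrm{tr}\,\Theta_\tau^2,\qquad|\Ric_{\hat g}(\partial_r,X)|\leq C\frac{\dot\tau}{r^2}.
\end{align}
Here $C$ depends only on the path, and we take it so large that $\mathrm{tr}\,\Theta_s^2\leq C$. Every sectional curvature of $g^s$ is a convex combination of the radial value $-f''/f\geq0$ and a tangential value $(\sec_{h_s}-f'^2)/f^2$.

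Put $c=(k_0-1)/(4A^2)$. Choose $\Lambda$ with $c(\Lambda/A-C)\geq C^2$, and then choose $\eta\in(0,1)$ with
$$\Lambda\eta<A-1,\qquad(1+\Lambda\eta)^2\leq\tfrac12(1+k_0),\qquad C\eta\leq\min\{c,\tfrac12\}.$$
Fix a smooth nondecreasing function $\xi$ with $\xi=0$ on $(-\infty,0]$, $\xi=1$ on $[1,\infty)$ and $\xi'(\frac12)>0$. Let $t_0=\log r_0$.

We first define $\tau$. Since $\kappa$ is nonincreasing and $\int r\kappa\,dr=\infty$, the numbers $a_j=\min\{1,e^{2j}\kappa(2e^{j+1})\}$, $j\in\mathbb{N}$, have infinite sum. So we can choose finitely many numbers $c_j\geq0$, with $j\geq t_0+1$, such that $\sum c_j=1$ and $c_j\max(\xi'+|\xi''|)\leq\eta a_j$. Put $\tau(t)=\sum c_j\xi(t-j)$. Then $\tau=0$ for $t\leq t_0+1$, $\tau=1$ for large $t$, and
\begin{align}\label{4.3}
\dot\tau+|\ddot\tau|\leq\eta\min\{1,r^2\kappa(2r)\}.
\end{align}
In particular $\mu:=\Lambda\int_\R\dot\tau^2\,dt\leq\Lambda\eta$. Now define $f$ by $f(0)=0$ and
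$$f'(e^t)=1+(A-1-\mu)\bigl(1-\xi(t-t_0)\bigr)+\Lambda\int_t^\infty\dot\tau(u)^2\,du.$$
Then $f$ is concave, $f=Ar$ for $r\leq r_0$, and $f'=1$ for large $r$. This proves (1).

For $t\leq t_0+1$, the metric is a warped product over $h_0$, and $\sec_{h_0}>A^2\geq f'^2$. Hence $\sec\geq0$ there, and $\Ric>0$ at $t=t_0+\frac12$, where $f''<0$.

For $t\geq t_0+1$, we have $f'\leq1+\Lambda\eta$ and $-f''=\Lambda\dot\tau^2/r$. So the tangential curvatures of $g^s$ are at least $2c/r^2$. Since $n\geq3$, (\ref{4.1})--(\ref{4.3}) give
$$\Ric(X,X)\geq\frac{c}{r^2},\qquad\Ric(\partial_r,\partial_r)\geq\Bigl(\frac{\Lambda}{A}-C\Bigr)\frac{\dot\tau^2}{r^2}.$$
By the choice of $\Lambda$, the product of these two lower bounds is at least $\Ric(\partial_r,X)^2$. This proves (2). Since $\sec_{g^s}\geq0$, (3) follows from (\ref{4.1}) and (\ref{4.3}).

Finally, $r^2|\sec|$ is bounded independently of $r_0$. On the slab $\{|r-r(x)|\leq2\}$, the metric $\hat g$ is within a factor $1+O(1/r(x))$ of the product metric $dr^2+f(r(x))^2h_s$ for some $s$. The metrics $h_s$ form a compact family, so (4) holds when $r_0$ is large.
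\end{proof}

\subsection{Long and thin links}

For $\alpha\in(0,\frac14]$ and $\epsilon\in(0,1]$, consider the convex cone
$$\mathcal{K}_{\alpha,\epsilon}=\Bigl\{(z,y)\Bigm|y_1+2\alpha z\geq\sqrt{\alpha^2z^2+\epsilon^{-2}|y'|^2}\Bigr\}.$$
By the link of a convex cone we mean the intersection of its boundary with the unit sphere, with the induced metric.

\begin{lem}\label{lem4.2}
Suppose $\sigma>0$ and $\alpha\in(0,\frac14]$. Then for some $\epsilon\in(0,1)$, there is a path as in Proposition \ref{prop4.1} from the link of $\{|y|\leq\sigma z\}$ to the link of $\mathcal{K}_{\alpha,\epsilon}$.
\end{lem}

\begin{proof}
All of these cones have the form $G\mathcal{C}$, where $\mathcal{C}=\{|y|\leq z\}$ and $G\in GL^+(n+1,\R)$. The second fundamental form of $\partial(G\mathcal{C})\setminus\{0\}$ is semidefinite and its kernel is the radial direction, because this property is preserved by linear isomorphisms. By the Gauss equation, the link has $\sec>1$. We parametrize it by $u\mapsto G(1,u)/|G(1,u)|$, $u\in\Sp^{n-1}$.

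Since $GL^+(n+1,\R)$ is connected, there is a smooth path of such links from that of $\{|y|\leq\sigma z\}$ to that of $\mathcal{K}_{\alpha,1}$. Let $V_*>0$ be the least volume along it.

The part of $\mathcal{K}_{\alpha,\epsilon}$ in the unit ball lies in the box $[-1,1]^2\times[-2\epsilon,2\epsilon]^{n-1}$, whose boundary has area $O(\epsilon^{n-2})$. Since $n\geq3$, the volume of the link tends to $0$ with $\epsilon$. Continue the path by decreasing $\epsilon$ from $1$, and stop when the volume first equals $V_*/2$. After a reparametrization near the junction, the whole path is smooth.
\end{proof}

\subsection{Caps}\label{sec4.3}

\begin{lem}\label{lem4.3}
There is $w=w(n)\geq1$ with the following property. For every $\beta\in(0,1]$, the cone $\{|y|\leq\beta z\}$ contains a closed convex set of revolution $\mathcal{T}_\beta$ which coincides with the cone in $\{z\geq3w/(2\beta)\}$ and on which $\min z=w/\beta$. Its boundary is smooth, with principal curvatures at most $\frac1{10}$.
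\end{lem}

\begin{proof}
For $\beta\in[0,1]$, consider the convex function $F_\beta(\zeta,y)=\smax(|y|-1-\beta\zeta,-\zeta)$. By (\ref{smax}), $\{F_\beta\leq0\}$ is contained in $\{\zeta\geq0,\ |y|\leq1+\beta\zeta\}$ and coincides with this set for $\zeta\geq\frac15$. The only zero of $F_\beta$ on the axis $y=0$ is the origin, near which $F_\beta=-\zeta$. So $F_\beta$ is smooth near its zero set. Its gradient does not vanish there, because $F_\beta$ is convex and takes negative values.

The principal curvatures of the zero set are bounded uniformly in $\beta\in[0,1]$. This holds by compactness for $\zeta\leq1$, and for $\zeta\geq1$ they are at most $1$. For $\beta>0$, put $z=\zeta+1/\beta$ and dilate by a large constant $w$.
\end{proof}

We define the \emph{cap} $T_\beta=\partial\mathcal{T}_\beta\cap\{z\leq2w/\beta\}$. It is a rotationally symmetric disc of radius at least $1/\beta$ and volume at least $c(n)/\beta$. The distance spheres about its center have area at most $C(n)$. Note also that $\partial\mathcal{T}_1$ gives an admissible metric on $\R^n$.

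\subsection{The model hypersurface}

\begin{prop}\label{prop4.4}
Suppose $L\geq100$, $\alpha=\frac1{4L}$, $\epsilon\in(0,1)$ and $\sigma_0=\min\{L^{-2},\alpha\epsilon/4\}$. Then there is $c>0$ such that, for every $\sigma\in[0,\sigma_0]$, there is a closed convex set
$$K\subset\{z\geq-L,\ |y|\leq3+\sigma z\}$$
with the following properties. Here $S=\partial K$, $v=(0,-e_1)$ and $q=(-L,0)$.
\begin{enumerate}
\item $K$ coincides with $v+\mathcal{K}_{\alpha,\epsilon}$ in $B_c(v)$, with $q+\{|y|\leq3z/L\}$ in $B_c(q)$, and with $\{|y|\leq3+\sigma z\}$ for large $z$.
\item $S\setminus\{v,q\}$ is smooth. Outside $B_{c/2}(v)\cup B_{c/2}(q)$, its principal curvatures are bounded independently of $\sigma$.
\item For $x,x'\in S\cap\{z\leq L^2\}$, the length distance of $S$ satisfies
$$|z(x)-z(x')|\leq d_S(x,x')\leq|z(x)-z(x')|+21.$$
\end{enumerate}
\end{prop}

\begin{proof}
Put $\rho(z)=-\smax(-3-3z/L,-3-\sigma z)$. This function is smooth and concave, and $\rho(0)\geq2$. Moreover $\rho\leq\min\{3+3z/L,3+\sigma z\}$, with equality for $|z|\geq L/2$. Define the convex functions
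$$P=\sqrt{\alpha^2z^2+\epsilon^{-2}|y'|^2}-2\alpha z-y_1-1,\qquad Q=|y|-\rho(z),\qquad\Phi=\smax(P,Q),$$
and let $K=\{\Phi\leq0\}$. Since $\Phi(0)<0$, we have $S=\{\Phi=0\}$. By (\ref{smax}), $P\leq0$ and $Q\leq0$ on $K$, and $\max\{P,Q\}\geq-\frac1{20}$ on $S$.

At $v$ we have $P=0$ and $Q\leq-1$. At $q$ we have $Q=0$ and $P=-\frac14$. So $\Phi=P$ near $v$ and $\Phi=Q$ near $q$, in neighborhoods independent of $\sigma$. If $Q\leq0$ and $z\geq z_1:=12/(\alpha\epsilon)$, then
$$P\leq-\alpha z+2\epsilon^{-1}(3+\sigma z)-1\leq-1.$$
Hence $K$ coincides with $\{Q\leq0\}$ in $\{z\geq z_1\}$. This proves (1).

The function $\Phi$ can fail to be smooth only on the two lines $\{y=0\}$ and $\{z=0,\ y'=0\}$. Both pass through the interior point $0$ of $K$, so each of their four half-lines meets $S$ at most once. The first line meets $S$ only at $q$, because $K$ contains its positive half. The second meets $S$ at $v$ and at $(0,\rho(0)e_1)$. Near the last point $\Phi=Q$, which is smooth there.

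Thus $\Phi$ is smooth near $S\setminus\{v,q\}$, jointly with the parameter $\sigma$, and its gradient does not vanish there by convexity. The curvature bound follows by compactness for $z\leq z_1$, and from the explicit form of $S$ for $z\geq z_1$. This proves (2).

The first inequality in (3) is clear. For the second, note that $K$ contains the half-line $\{y=0,\ z\geq-L\}$, and that $|y|\leq4$ on $K\cap\{z\leq L^2\}$. Move from $x$ straight away from the $z$-axis until $|y|=4$, then along the cylinder $\{|y|=4\}$, and then straight in to $x'$. (At $q$, any direction orthogonal to the axis will do.) This curve avoids $\mathrm{int}K$ and can be chosen of length at most $|z(x)-z(x')|+8+4\pi$. Its nearest point projection onto $K$ lies in $S$ and is no longer.
\end{proof}

\section{Proof of Theorem \ref{main-1}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main-1}]
Put $\alpha=\frac1{4L}$ and $\beta=\frac3L$. Outside a compact set $D_0\ni p$, the metric $g$ is a round cone, with radial coordinate $r$. Apply Lemma \ref{lem4.2} to this cone to get $\epsilon$ and a path of links, and let $\sigma_0$ be as in Proposition \ref{prop4.4}. Note that $\sigma_0$ does not depend on $E$.

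Choose $r_0$ so large that Proposition \ref{prop4.1} applies, that $\{r\geq r_0/2\}$ is disjoint from a ball about $p$ containing $D_0\cup E$, and that $d_g(p,\cdot)\leq2r_0$ on $\{r=r_0\}$ along curves which do not enter $\{r>r_0\}$. Replace $g$ on $\{r\geq r_0\}$ by the metric of Proposition \ref{prop4.1}. We obtain a complete metric $\hat g$ on $\R^n$ with $\Ric\geq0$, all of whose points are tame.

For large $R$, there is a compact smooth domain $D$, containing $D_0\cup\{r\leq r_1\}$ in its interior, whose exterior is isometric to $\partial\mathcal{K}_{\alpha,\epsilon}\setminus B_R(0)$. We fix $R$ so that this hypersurface has principal curvatures at most $\frac1{10}$. So far nothing depends on $\sigma$.

Let $\sigma\in(0,\sigma_0]$, let $S$ be given by Proposition \ref{prop4.4}, and let $\lambda$ be large. We modify the dilated hypersurface $\lambda S$ in two places.
\begin{description}
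\item[(i)] Near $\lambda q$ it is a round cone of slope $\beta$. We replace the part of this cone with $|y|\leq2w$ by the cap $T_\beta$.
\item[(ii)] Near $\lambda v$ it is a translate of $\partial\mathcal{K}_{\alpha,\epsilon}$. We replace its part in $B_R(\lambda v)$ by $(D,\hat g)$.
\end{description}
In both cases the metrics agree near the gluing sphere. So we obtain a smooth complete manifold $(M',g')$. Every lower bound imposed on $\lambda$ in this proof is independent of $\sigma$.

\begin{claim}
There is a diffeomorphism $M'\to\R^n$ which is the identity on $D_0\cup\{r\leq r_1\}$.
\end{claim}

\begin{proof}
After (i), the hypersurface still bounds an unbounded convex set which contains no line. Near $\lambda v$ it is the graph of a convex function over the $(z,y')$-hyperplane, and the part removed in (ii) lies over a smooth star-shaped disc. Smooth this function convexly near the center of the disc. The resulting hypersurface is diffeomorphic to $\R^n$, and $M'\setminus\mathrm{int}D$ is obtained from it by removing the interior of a smoothly embedded disc. By the disc theorem, $M'\setminus\mathrm{int}D$ is diffeomorphic to $\Sp^{n-1}\times[0,\infty)$. Thus both $M'$ and $\R^n$ are obtained from $D$ by attaching a collar.
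\end{proof}

From now on we regard $g'$ as a metric on $\R^n$. It equals $g$ on $E$.

\begin{claim}
For large $\lambda$, the metric $g'$ is admissible with slope $\sigma$.
\end{claim}

\begin{proof}
Outside $D$, the metric is that of a convex hypersurface. So $\Ric\geq0$ everywhere, and negative sectional curvature can occur only in $D_0$ and in $\{r_0\leq r\leq r_1\}$. On $D_0$, the distance to $p$ has not changed. On the second set, radial lines have unit speed, so $d_{g'}(p,\cdot)\leq2r$. Hence (A) follows from (3) of Proposition \ref{prop4.1} and the monotonicity of $\kappa$.

For large $\lambda$, the $5$-neighborhood of $D$ is the same as for $\hat g$. Also, all principal curvatures outside $D$ are at most $\frac1{10}$. This holds near $\lambda v$ by the choice of $R$, near $\lambda q$ by Lemma \ref{lem4.3}, and elsewhere by (2) of Proposition \ref{prop4.4}. This gives (B). Condition (C) follows from (1) of Proposition \ref{prop4.4}.
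\end{proof}

It remains to check (1)--(4). Define $\Pi:M'\to\lambda S$ by sending $D$ to $\lambda v$, sending $T_\beta$ to $\lambda q$, and taking the identity elsewhere. The two inserted pieces and the two removed pieces have intrinsic diameters bounded independently of $\lambda$ and $\sigma$. A curve in either space can be transferred to the other by replacing its part between the first and the last visit to each piece. Hence $\Pi$ changes distances by at most a constant independent of $\lambda$ and $\sigma$. We take $\lambda$ larger than this constant, and larger than $2R$ and $2w/\beta$.

Put $Z=z\circ\Pi$ and $U=\{Z<\lambda L^2\}$. Then (\ref{1.1}) follows from (3) of Proposition \ref{prop4.4}. On $\overline U$, the function $Z$ takes every value in $[-\lambda L,\lambda L^2]$, except possibly those within $R$ of $0$ or within $2w/\beta$ of $-\lambda L$. This proves (1) and (2).

Let $1\leq r\leq1/\sigma$. The coordinate $z$ is $1$-Lipschitz on the hypersurface, and $|z|\leq\lambda$ on $\partial D$. So $B_r(p)\setminus D$ lies in the part of a convex hypersurface contained in the solid cylinder $\{-\lambda L\leq z\leq\lambda+r,\ |y|\leq5\lambda\}$. Therefore
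$$V_{g'}(p,r)\leq\vol(D)+C(n)\lambda^{n-1}(\lambda L+r)\leq\Gamma r,$$
with $\Gamma$ independent of $\sigma$. This proves (3). Finally, (4) follows from (2) of Proposition \ref{prop4.1}.
\end{proof}

\section{Proof of Theorem \ref{main-2} and some corollaries}\label{sec6}

\subsection{From nonnegative to positive Ricci curvature}

We use a conformal change in the spirit of Aubin (\cite{Au70}) and Ehrlich (\cite{Eh76}).

\begin{lem}\label{lem6.1}
Suppose $g$ is a metric on $\R^n$ with $\Ric\geq0$. Suppose $\emptyset=\Omega_0\subset\subset\Omega_1\subset\subset\cdots$ is an exhaustion by bounded open sets, and $\Ric>0$ along every $\partial\Omega_i$. Then there is a smooth function $\varphi\leq0$ such that $e^{2\varphi}g$ has $\Ric>0$. Its $C^2$-norm on each $A_i=\overline\Omega_i\setminus\Omega_{i-1}$ can be made smaller than any prescribed positive number.
\end{lem}

\begin{proof}
The Ricci tensor of $e^{2\varphi}g$ is
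$$\Ric-(n-2)\Hess\,\varphi-(\Delta\varphi)g+(n-2)\bigl(d\varphi\otimes d\varphi-|d\varphi|^2g\bigr).$$
The points of $A_i$ where $\Ric$ is not positive definite form a compact subset of $\Omega_i\setminus\overline\Omega_{i-1}$. Choose a cutoff function $\psi_i\geq0$, compactly supported in $\Omega_i\setminus\overline\Omega_{i-1}$, which equals $1$ on an open neighborhood $O_i$ of these points.

The coordinate function $x_1$ on $\R^n$ has no critical point. So for large $\mu_i$, the function $u_i=e^{\mu_ix_1}$ satisfies $(n-2)\Hess\,u_i+(\Delta u_i)g>0$ on $A_i$. Put $\varphi=-\sum_i\eta_i\psi_iu_i$ with small $\eta_i>0$. On $O_i$, the new Ricci tensor is positive because of the term linear in $\eta_i$. On the compact set $A_i\setminus O_i$, it is positive by continuity.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorems \ref{main-2} and \ref{main-3}]
Let $g_0$ be the admissible metric given by $\partial\mathcal{T}_1$, and let $L_i=100+i$. We obtain $g_i$ by applying Theorem \ref{main-1} to $g_{i-1}$ and $L_i$. We write $\lambda_i,\Gamma_i,U_i,Z_i,\Omega_i$ for the resulting objects. The choices at step $i$ are made in the following order.

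The theorem first gives $\sigma_0$. Let $\theta_i>0$ be the limit of $V(p,r)/r^n$ for a metric with slope $\sigma_0$. We take $E=E_i$ to be the closed $g_{i-1}$-ball about $p$ of a radius $R_i$ so large that
\begin{itemize}
\item $E_i$ contains the Euclidean ball of radius $i$, and $\omega\geq2/\theta_i$ on $[R_i,\infty)$;
\item if $i\geq2$, then $R_i\geq\max\{R_{i-1},s_{i-1}\}+1$, and the $g_{i-1}$-ball of radius $R_i/3$ about $p$ contains $\overline U_{i-1}\cup\overline\Omega_{i-1}$.
\end{itemize}
The theorem then gives $\lambda_i$ and $\Gamma_i$. Choose $s_i\geq i$ with $\Gamma_i(s_i+1)\leq s_i\omega(s_i)/i$. In case (a) we take $\sigma=\sigma_0$. In case (b) we take $\sigma=\min\{\sigma_0,1/(s_i+1)\}$.

If two complete metrics agree on a closed ball of radius $R$ about $p$, then they have the same distance to $p$ on this ball, and the same mutual distances on the ball of radius $R/3$. Hence there is a smooth complete metric $g_\infty$ on $\R^n$ which equals $g_i$ on $E_{i+1}$ for every $i$. It satisfies (A) and (B), and for every $i$ it satisfies (1), (2) and (4) of Theorem \ref{main-1}.

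In case (a), the Bishop--Gromov inequality for $g_i$ gives
\begin{align}\label{6.1}
V_{g_\infty}(p,r)\geq\theta_ir^n\geq2r^n/\omega(r)\qquad\text{for }R_i\leq r\leq R_{i+1}.
\end{align}
In case (b), (3) of Theorem \ref{main-1} gives
\begin{align}\label{6.2}
V_{g_\infty}(p,s_i+1)\leq s_i\omega(s_i)/i.
\end{align}

Now apply Lemma \ref{lem6.1} to $g_\infty$ and the sets $\Omega_i$, and put $g=e^{2\varphi}g_\infty$. We take $\varphi$ so small that $e^{n\varphi}\geq\frac12$, that the sectional curvatures at each point $x$ change by at most $\min\{1,\frac12\kappa(d_{g_\infty}(p,x))\}$, and that
$$\sum_i\Bigl(\max_{A_i}e^{-\varphi}-1\Bigr)\diam_{g_\infty}(A_i)\leq1.$$
Then $g$ is complete, $g\leq g_\infty$, and $\Ric_g>0$. The part of a minimizing $g$-geodesic in $A_i$ has $g$-length at most $\diam_{g_\infty}(A_i)$. Therefore
\begin{align}\label{6.3}
d_{g_\infty}-1\leq d_g\leq d_{g_\infty}.
\end{align}
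Now (1) and (3) of Theorem \ref{main-3} follow from (A), (B) and (\ref{6.1})--(\ref{6.3}). From here on, $d$, $V$ and $b_p$ refer to $g$.

\begin{claim}\label{claim6.2}
$|b_p-Z_i|\leq69\lambda_i$ on $U_i$.
\end{claim}

\begin{proof}
By (\ref{1.1}) and (\ref{6.3}),
\begin{align}\label{6.4}
\bigl|d(x,x')-|Z_i(x)-Z_i(x')|\bigr|\leq23\lambda_i\qquad\text{for }x,x'\in\overline U_i.
\end{align}
Hence $\diam(\partial U_i)\leq23\lambda_i$, and $d(x,\partial U_i)$ differs from $\lambda_iL_i^2-Z_i(x)$ by at most $23\lambda_i$. Apply Lemma \ref{lem3.1} at $x$ and at $p$, and subtract. Since $b_p(p)=Z_i(p)=0$, the claim follows.
\end{proof}

Let $x_i$ be the center of the cap $T_{3/L_i}\subset U_i$, so that $Z_i(x_i)=-\lambda_iL_i$. By (\ref{6.4}) and Claim \ref{claim6.2},
$$|d(p,x_i)-\lambda_iL_i|\leq23\lambda_i,\qquad b_p(x_i)\leq-\lambda_i(L_i-69).$$
Since $L_i\to\infty$ and $b_p\geq-d(p,\cdot)$, this proves (\ref{1.2}).

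By (\ref{3.1}), the Busemann function of any point or ray is unbounded from below. It is also unbounded from above. The complement of a Euclidean ball in $\R^n$ is connected, so this function takes every real value outside every compact set. This completes the proof of Theorem \ref{main-2}.

It remains to prove (2) of Theorem \ref{main-3}. If $1\leq r\leq L_i/3-1$, then the $g_\infty$-ball of radius $r+1$ about $x_i$ lies in the cap. So
$$V(x_i,r)\leq V_{g_\infty}(x_i,r+1)\leq C(n)r.$$
Moreover, the concentric discs about $x_i$ in the cap have boundaries of $g$-area at most $C(n)$. Their $g$-volumes vary continuously from $0$ to at least $c(n)L_i$. Letting $i\to\infty$, we obtain both assertions of (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{main-4}]
Let $\ell_i\to\infty$ with $\ell_i/L_i^2\to0$, and divide $d$ and $Z_i$ by $\lambda_i\ell_i$. By (\ref{6.4}), $U_i$ then contains a ball about $p$ whose radius tends to infinity. The rescaled function sends $p$ to $0$ and has distortion at most $23/\ell_i$. Its image is $\ell_i^{-1}$-dense in $[-L_i/\ell_i,L_i^2/\ell_i]$.

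For $\ell_i=L_i^{1/2}$ the pointed limit is $(\R,0)$. For $\ell_i=L_i/a$ with $a>0$ it is $([0,\infty),a)$. For $\ell_i=L_i^{3/2}$ it is $([0,\infty),0)$.
\end{proof}

\section{Proof of Theorem \ref{main-5}}\label{sec7}

The proof begins by finding cylinders at infinity, as in \cite{AP23} and \cite{Z25}. We then ask on which side of these cylinders the point $p$ lies.

\begin{proof}[Proof of Theorem \ref{main-5}]
Suppose $M$ does not have linear volume growth. There are $r_i\to\infty$ and balls of radius $2r_i$ with volume at most $Cr_i$. Move the center of each ball a distance $r_i$ along a ray. We obtain minimizing unit speed geodesics $\gamma_i:[-r_i,r_i]\to M$, with midpoints $x_i$, such that $V(x_i,r_i)\leq Cr_i$. By (\ref{CY}),
\begin{align}\label{7.1}
V(x_i,r)\leq C'r\qquad\text{for }0<r\leq r_i.
\end{align}
In particular $x_i\to\infty$, since otherwise the volume growth would be linear.

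After passing to a subsequence, $(M,x_i)$ converges to a product $\R\times Y$, and $\gamma_i$ converges to a line $\R\times\{y_0\}$. The space $Y$ is compact. Otherwise the limit would contain a flat half-plane through the base point. Then, for each large $r$ and all large $i$, $B_r(x_i)$ would contain at least $cr^2$ disjoint unit balls. Since $M$ is noncollapsed, this contradicts (\ref{7.1}). Put $\delta=\diam(Y)+1$.

The functions $u_i=d(\gamma_i(-r_i),\cdot)-r_i$ subconverge to a $1$-Lipschitz function on $\R\times Y$ which equals the first coordinate on $\R\times\{y_0\}$. Such a function equals the first coordinate everywhere. So for large $i$, the set
$$N_i=\{x\in B_{3\delta}(x_i)\mid|u_i(x)|\leq1\}$$
is a compact subset of $B_{2\delta}(x_i)$. Let $\Sigma_i=N_i\cap\{u_i=0\}$.

\begin{claim}\label{claim7.1}
For large $i$, the points $\gamma_i(\pm r_i)$ lie in different components of $M\setminus\Sigma_i$.
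\end{claim}

\begin{proof}
Define a continuous map $\vartheta_i:M\to\R/2\mathbb{Z}$ by $\vartheta_i=u_i$ on $N_i$ and $\vartheta_i=1$ elsewhere. Then $\vartheta_i^{-1}(0)=\Sigma_i$. If the claim fails for $i$, we can close up $\gamma_i$ by a path in $M\setminus\Sigma_i$. This gives a loop $c_i$ on which $\vartheta_i$ has degree one.

Suppose this happens for infinitely many indices. Fix one such $i$, and choose another such index $j$ for which $N_j$ is disjoint from $N_i\cup c_i$. Then $(\vartheta_i,\vartheta_j)$ maps $M$ to a wedge of two circles. Its degrees on $c_i$ and $c_j$ are $(1,0)$ and $(k,1)$ for some $k$. After joining these loops to a base point, their images therefore generate a noncyclic subgroup of a free group. So $\pi_1(M)$ has a finitely generated subgroup of exponential growth, which contradicts \cite{Mi68}.
\end{proof}

If both components in Claim \ref{claim7.1} were unbounded, then $M$ would have two ends, and hence linear volume growth. So one of them, which we call $U_i$, is bounded. It satisfies $\partial U_i\subset\Sigma_i\subset B_{2\delta}(x_i)$. It contains an endpoint $q_i$ of $\gamma_i$, and $d(q_i,\partial U_i)\geq|u_i(q_i)|=r_i$. For fixed $R$ and large $i$, the ball $B_R(p)$ misses $\Sigma_i$, so it is either contained in $U_i$ or disjoint from it.

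Suppose $p\in U_i$ for infinitely many $i$. Then Lemma \ref{lem3.2} and (\ref{7.1}) give
$$V(p,R)\leq2R\,C'(2\delta+1)\qquad\text{for every }R>0,$$
contrary to our assumption. Hence $U_i$ is disjoint from any given compact set for large $i$. By Lemma \ref{lem3.1},
$$b_p(q_i)\leq\min_{\partial U_i}b_p+4\delta-r_i.$$
Since $r_i\to\infty$, the theorem follows.
\end{proof}

\end{document}
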